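\documentclass[reqno,a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\g}{\gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\LS}{\limsup_{\delta,n}}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{On flows associated to vector fields of bounded deformation in Wiener spaces: an approach by partial transport}
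\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

In this paper we prove existence, uniqueness and stability of the flow of a vector field $b$ on a Wiener space $(E,\H,\g)$ when the symmetric part $\Ee b$ of its derivative is only a \emph{measure}, with finite total variation in the \emph{operator} norm of the Cameron--Martin space $\H$.

The finite-dimensional theory was founded by DiPerna and Lions \cite{DL} for Sobolev fields, and extended to $BV$ fields by Ambrosio \cite{A} and Bianchini and Bonicatto \cite{BB}. In Wiener spaces, the results of \cite{Cr,Pe,BM} require exponential integrability of the operator norm of $\nabla b$. Ambrosio and Figalli \cite{AF} asked instead that the Hilbert--Schmidt norm of $\Ee b$ belong to $L^q(\g)$ for some $q>1$. Neither condition implies the other. Our condition on the derivative is weaker than both.

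We first specify the class of flows. Let $\Omega:=C([0,T];E)$, and let $|\cdot|$ be the norm of $\H$. For a measure $\eta$ on $\Omega$, we write $\eta_t$ for its image under $\omega\mapsto\omega(t)$. The total variation of a measure is denoted by $\|\cdot\|$.

\begin{definition}[Regular and tame flows]\label{dflow}
Let $b:(0,T)\times E\to\H$ be Borel. A \emph{$b$-plan} is a finite positive measure $\eta$ on $\Omega$ such that $\eta$-a.e.\ $\omega$ satisfies
$$
\int_0^T|b_s(\omega(s))|\,ds<\infty,\qquad
\omega(t)=\omega(0)+\int_0^tb_s(\omega(s))\,ds\quad\forall t\in[0,T].
$$
It is \emph{$L^r$-regular} if $\eta_t=u_t\g$ with $\sup_t\|u_t\|_{L^r(\g)}<\infty$. It is \emph{tame} if for every $\e>0$ there is an $L^\infty$-regular $\eta'\le\eta$ with $\|\eta-\eta'\|\le\e$.

A Borel map $x\mapsto X(\cdot,x)\in\Omega$ with $X(0,x)=x$ is a tame (resp.\ $L^r$-regular) \emph{$b$-flow} if its law under $\g$ is a tame (resp.\ $L^r$-regular) $b$-plan. A plan $\eta$ is \emph{carried by} $X$ if $\omega=X(\cdot,\omega(0))$ for $\eta$-a.e.\ $\omega$.
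\end{definition}

The $L^r$-regular flows are those of \cite{AF}. A flow is tame if it has bounded compression once an arbitrarily small set of starting points is discarded. Global $L^\infty$ bounds fail even for translations, while $L^r$ bounds with $r<\infty$ are too weak at our level of regularity (Remark~\ref{rsharp}).

Our main result is the following. The identity $\Ee b=P\mu$ is defined by integration by parts in Definition~\ref{dBD}, and $\div_\g$ is the Gaussian divergence.

\begin{theorem}[Existence and uniqueness for fields of bounded deformation]\label{main1}
Let $b\in L^1\bigl((0,T);L^1(\g;\H)\bigr)$ satisfy, for a.e.\ $t\in(0,T)$:
\begin{itemize}
\item[(i)] $\Ee b_t=P_t\mu_t$ with $\|P_t\|_\op\le1$, where $(\mu_t)$ is a Borel family of positive measures on $E$ with $\int_0^T\|\mu_t\|\,dt<\infty$;
\item[(ii)] $\div_\g b_t\in L^1(\g)$;
\item[(iii)] $\int_E\exp\bigl([\div_\g b_t]^-/k(t)\bigr)\,d\g\le2$, where $k\in L^1(0,T)$ is positive.
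\end{itemize}
Then there is a tame $b$-flow $X$, and every tame $b$-plan is carried by $X$. In particular the tame $b$-flow is unique up to $\g$-negligible sets. Moreover the density $u_t$ of $X(t,\cdot)_\#\g$ satisfies
\begin{equation}\label{Ls}
\int_Eu_t^r\,d\g\le\operatorname*{ess\,sup}_{s\in(0,T)}\int_E\exp\bigl(Tr[\div_\g b_s]^-\bigr)\,d\g
\qquad\forall r\in(1,\infty),\ t\in[0,T],
\end{equation}
and $X$ is $L^\infty$-regular if $[\div_\g b]^-\in L^1\bigl((0,T);L^\infty(\g)\bigr)$.
\end{theorem}

When the bound on $\Ee b$ is a function, an upper bound suffices, and more integrability gives a larger uniqueness class.

\begin{theorem}[One-sided bounds]\label{main2}
Let $1\le q<\infty$, and let $b\in L^1\bigl((0,T);L^q(\g;\H)\bigr)$ satisfy {\rm(ii)}, {\rm(iii)} and
\begin{itemize}
\item[(i$'$)] $\Ee b_t\le g_tI$ for a.e.\ $t$, where $g\in L^1\bigl((0,T);L^q(\g)\bigr)$ is nonnegative.
\end{itemize}
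Then the conclusions of Theorem~\ref{main1} hold, and every $L^{q'}$-regular $b$-plan is also carried by $X$.
\end{theorem}

Let us compare these statements with earlier work. The main theorem of \cite{AF} assumes $|b|\in L^1_tL^p_x$, $\|\Ee b\|_{HS}\in L^1_tL^q_x$ and $\div_\g b\in L^1_tL^q_x$, with $p,q\in(1,\infty)$, and $\exp(c[\div_\g b]^-)\in L^\infty_tL^1_x$ with $c\ge T\max\{p',q'\}$. It is contained in Theorem~\ref{main2}, applied with the exponent $\min\{p,q\}$; by Jensen's inequality, any $c>0$ gives (iii).

Trevisan \cite{T} proved renormalization of bounded solutions, and hence uniqueness of $L^\infty$-regular flows, for $BV$ fields. There the \emph{whole} derivative is a measure with values in the \emph{Hilbert--Schmidt} operators, $b\in L^1_tL^p_x$ with $p>1$, and the divergence is integrable. The abstract theory of Ambrosio and Trevisan \cite{AT} bounds $\Ee b$ as a bilinear form, which is a condition of operator type, but it is two-sided and needs an exponent $q>1$. Quantitative estimates for $W^{1,q}$ fields, $q>1$, are in \cite{ABT}.

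Theorem~\ref{main1} goes beyond the literature even when $E=\R^d$. There the known results concern special fields of bounded deformation \cite{ACM,ABRV}, and the case of general divergence-free $BD$ fields is recorded as open in \cite{ABRV}; see Remark~\ref{rex}.

We do not treat a singular divergence, which \cite{BB,ABRV} allow for $BV$ fields in $\R^d$. Nor do we treat one-sided bounds by singular measures, or renormalization of signed solutions.

Our proof uses no commutator. We compare two positive solutions of the continuity equation by transporting the first one, the demand, into a large multiple $\Lambda$ of the second one, the supply. Moving a unit of mass from $y$ to $x$ costs $|x-y|^2/(2\delta^2)$, and unserved demand costs $1$. The time derivative of the optimal cost is an integral of $\Ee b$ along segments, so it sees only the operator norm. Displacement convexity \cite{M} bounds the density of these segments, independently of the dimension. This gives Theorem~\ref{main2}.

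Two more ingredients are needed for the singular part of $\Ee b$. First, we show that it contributes at most $C\Lambda(\log\Lambda)^{-1/2}\int\phi\,d\mu_t$, where $\phi\ge0$ is the Kantorovich potential of the supply. Second, after discarding few trajectories, we represent the relevant part of $\mu_t\,dt$ by marking at most one point on each trajectory of the supply. Doubling the weight of a trajectory at its marked point creates a source, which cancels that contribution.

Transport distances were used for uniqueness in the DiPerna--Lions theory by Seis \cite{S}, with logarithmic costs. Density bounds along displacement interpolations appear in Loeper's uniqueness proof for the Vlasov--Poisson system \cite{L}. The marked points come from Kellerer's duality \cite{K}, which \cite{BB,ABRV} apply to pairs of trajectories. We also rely on the structure theorem of De Philippis and Rindler \cite{DR}. The passage from the continuity equation to the flow follows \cite{A,AF}.

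Section~\ref{sprel} collects notation and preliminary facts. Section~\ref{scomp} proves a comparison principle, and Section~\ref{sflow} deduces the two theorems from it. The estimate for the singular part is stated in Section~\ref{scomp} and proved in Section~\ref{sfd}.

\section{Notation and preliminary results}\label{sprel}

\noindent{\bf Wiener space.} We refer to \cite{Bo} for background. Here $E$ is a separable Banach space and $\g$ is a centered non-degenerate Gaussian measure on it. The embedding $\H\subset E$ is compact. We fix a sequence $(e_i^*)\subset E^*$, orthonormal in $L^2(\g)$, which separates the points of $E$. It generates the Borel $\sigma$-algebra and induces an orthonormal basis $(e_i)$ of $\H$. Set
$$
\pi_nx:=\sum_{i\le n}e_i^*(x)e_i,\qquad\H_n:=\pi_n(E),\qquad\H_\infty:=\bigcup_n\H_n,
$$
and $\hat h:=\sum_i\langle h,e_i\rangle e_i^*$ for $h\in\H_\infty$. We identify $\H_n$ with $\R^n$, with standard Gaussian $\g_n$, and a function $\zeta$ on $\R^n$ with the cylindrical function $\zeta\circ\pi_n$. We take $\dim E=\infty$; the finite-dimensional case follows by adding variables on which nothing depends.

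A \emph{test function} is an element of some $C_b^\infty(\R^n)$. Test functions are dense in $L^1$ of any finite measure on $E$. We denote by $\B_\delta$ the class of functions on some $\R^n$ which are bounded by $1$ in modulus and are $1/\delta$-Lipschitz. We write
$$
D_h\zeta:=\zeta(\cdot+h)-\zeta,\qquad a\odot c:=\tfrac12(a\otimes c+c\otimes a),\qquad
\LS:=\limsup_{\delta\downarrow0}\limsup_{n\to\infty}.
$$
For a smooth field $v$ in $\R^n$, $\Ee v$ is the symmetric part of $\nabla v$.

\smallskip
\noindent{\bf Divergence and deformation.} For $b\in L^1(\g;\H)$, the function $\div_\g b\in L^1(\g)$, when it exists, is defined by $\int\zeta\div_\g b\,d\g=-\int\langle\nabla\zeta,b\rangle\,d\g$ for all test functions $\zeta$.

\begin{definition}[Bounded deformation]\label{dBD}
Let $b\in L^1(\g;\H)$. Let $\mu$ be a finite positive measure on $E$, and let $P(x)$ be symmetric operators on $\H$ with Borel matrix entries and $\|P\|_\op\le1$. We write $\Ee b=P\mu$ if
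\begin{equation}\label{ibp}
\int_E\langle b,h\rangle\,(\hat h\zeta-\partial_h\zeta)\,d\g=\int_E\zeta\,\langle Ph,h\rangle\,d\mu
\end{equation}
for all $h\in\H_\infty$ and all test functions $\zeta$ such that $\hat h\zeta$ is bounded. We write $\Ee b\le gI$ if, for all such $h$ and $\zeta\ge0$, the left hand side is at most $|h|^2\int\zeta g\,d\g$.
\end{definition}

The operators $P(x)$ need not be compact. On the singular set, however, they have rank at most two.

\begin{lemma}[Structure of the singular part]\label{lrank}
Let $\Ee b=P\mu$ and let $Z$ be a $\g$-negligible Borel set. Then, for $\mu$-a.e.\ $x\in Z$, we have $P(x)=w(x)\,a(x)\odot c(x)$ with $|a(x)|=|c(x)|=1$, where $w$ is Borel and $0\le w\le2$.
\end{lemma}

\begin{proof}
Fix $N\ge2$, and write $E=\R^N\times E'$ and $\g=\g_N\times\g'$, with $E'=\ker\pi_N$. Decompose $\mu=\int\mu_y\,d\g'(y)+\mu'$, where the marginal of $\mu'$ on $E'$ is singular with respect to $\g'$. Use \eqref{ibp} with $h\in\H_N$ and $\zeta(z,y)=\xi(z)\xi'(y)$, $\xi\in C_c^\infty(\R^N)$. The resulting identity extends from test functions $\xi'$ to all bounded Borel $\xi'$.

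It follows that $P_N:=\pi_NP\pi_N$ vanishes $\mu'$-a.e. It also follows that, for $\g'$-a.e.\ $y$, the field $\pi_Nb(\cdot,y)$ has distributional symmetric gradient $G^{-1}P_N\mu_y$, where $G$ is the density of $\g_N$. By \cite[Theorem~1.7]{DR}, the polar of the singular part of the symmetric gradient of a $BD_{\rm loc}(\R^N)$ field is a.e.\ of the form $a\odot c$. Almost every section of $Z$ is Lebesgue negligible. Hence, for $\mu$-a.e.\ $x\in Z$, all the matrices $P_N(x)$ have this form, possibly with $a=0$.

For such $x$, the quadratic form of $P(x)$ is not definite on any plane of $\H_\infty$, and by density on any plane of $\H$. So its positive and negative parts have rank at most one, and
$$
P(x)=v\otimes v-v'\otimes v'=(v+v')\odot(v-v'),\qquad v\perp v'.
$$
The claim holds with $w=|v|^2+|v'|^2=\|P^+\|_\op+\|P^-\|_\op$.
\end{proof}

\noindent{\bf Finite-dimensional smoothing.} Choose $\e_n>0$ with $\e_n(n+\|\pi_n\|_{\mathcal L(E,\H)})\to0$. Let $p_n(x,\cdot)$ be the image of $\g_n$ under $y\mapsto e^{-\e_n}\pi_nx+\sqrt{1-e^{-2\e_n}}\,y$. For a finite measure $\nu$ on $E$, let $R_n\nu$ be the density of $\int p_n(x,\cdot)\,d\nu(x)$ with respect to $\g_n$. This is a smooth function, whose derivatives are locally bounded by multiples of $\|\nu\|$. For positive $\nu$, dominated convergence gives $\iint1\wedge|z-\pi_nx|\,p_n(x,dz)\,d\nu(x)\to0$. Therefore, for fixed $\delta$,
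\begin{equation}\label{Rn}
\int\zeta\,R_n\nu\,d\g_n-\int_E\zeta\,d\nu\to0\qquad\text{uniformly in the functions $\zeta\in\B_\delta$ on $\R^n$.}
\end{equation}
The function $R_n(f\g)$ is obtained from $f$ by a conditional expectation followed by the Ornstein--Uhlenbeck operator $T_{\e_n}$. So $f\mapsto R_n(f\g)$ obeys Jensen's inequality, and converges strongly to the identity in $L^q(\g)$ for $q<\infty$.

We set $b^n:=e^{-\e_n}R_n((\pi_nb)\g)$. Then $b^n\to b$ in $L^q(\g;\H)$ whenever $b$ belongs to this space. The symmetry of $T_\e$ and the relation $\nabla T_\e=e^{-\e}T_\e\nabla$ give, under the respective assumptions,
\begin{equation}\label{commute}
\div_\g b^n=R_n\bigl((\div_\g b)\g\bigr),\qquad
\Ee b^n=e^{-2\e_n}R_n(\pi_nP\pi_n\,\mu),\qquad
\Ee b^n\le R_n(g\g)I.
\end{equation}

\smallskip
\noindent{\bf Partial transport.} Let $\alpha,\sigma\ll\g$ be finite positive measures, and let $\alpha^n,\sigma^n$ be their images under $\pi_n$. Define
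$$
W_{n,\delta}(\alpha,\sigma):=\min_\Gamma\Bigl\{\int\frac{|x-y|^2}{2\delta^2}\,d\Gamma(x,y)+\|\alpha\|-\|\Gamma\|\Bigr\},
$$
where $\Gamma\ge0$ has marginals $\Gamma^1\le\alpha^n$ and $\Gamma^2\le\sigma^n$. Kantorovich duality, after the addition of an auxiliary point as in \cite[\S2]{CM}, gives
\begin{equation}\label{dual}
W_{n,\delta}=\max\Bigl\{\int\psi\,d\alpha-\int\phi\,d\sigma\ :\ \psi,\phi:\R^n\to[0,1],\ \ \psi(x)-\phi(y)\le\frac{|x-y|^2}{2\delta^2}\Bigr\}.
\end{equation}
Taking conjugates, we can choose a maximizing pair of $\sqrt2/\delta$-Lipschitz functions, which we call \emph{potentials}. For an optimal $\Gamma$, the constraint is an equality $\Gamma$-a.e. Moreover $\psi=1$ holds $(\alpha^n-\Gamma^1)$-a.e., and $\phi=0$ holds $(\sigma^n-\Gamma^2)$-a.e., so the gradients vanish there. With the notation
$$
h:=\frac{x-y}{\delta},\qquad z_s:=y+s(x-y),
$$
we have $|h|\le\sqrt2$ and $\delta\nabla\psi(x)=\delta\nabla\phi(y)=h$ for $\Gamma$-a.e.\ $(x,y)$.

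The plan $\Gamma$ is optimal for the quadratic cost between its own marginals. By McCann's Jacobian equation \cite{M}, the concavity of $\log\det$ and the log-concavity of the Gaussian density, $(z_s)_\#\Gamma=v_s\g_n$ with $v_s(z_s)\le v_0(y)^{1-s}v_1(x)^s$ $\Gamma$-a.e. H\"older's inequality then gives
\begin{equation}\label{mccann}
\|v_s\|_{L^r(\g_n)}\le\Bigl\|\frac{d\sigma}{d\g}\Bigr\|_{L^r(\g)}^{1-s}\Bigl\|\frac{d\alpha}{d\g}\Bigr\|_{L^r(\g)}^{s}\qquad\forall r\in(1,\infty].
\end{equation}

\begin{lemma}\label{llimit}
We have $\lim_{\delta\downarrow0}\lim_{n\to\infty}W_{n,\delta}=\|(\alpha-\sigma)^+\|$. For any choice of optimal plans, $\LS\int|h|^2\,d\Gamma=0$.
\end{lemma}

\begin{proof}
By \eqref{dual}, $W_{n,\delta}$ increases with $n$ to a limit $W_\delta\le\|(\alpha-\sigma)^+\|$. If $\phi$ is a test function with values in $[0,1]$, then $\psi=(\phi-\delta^2\|\nabla\phi\|_\infty^2/2)^+$ is admissible. So $\liminf_\delta W_\delta\ge\int\phi\,d(\alpha-\sigma)$, and the first claim follows. Using $\Gamma$ as a competitor at scale $2\delta$ gives $\frac38\int|h|^2\,d\Gamma\le W_{n,\delta}-W_{n,2\delta}$, which proves the second.
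\end{proof}

Finally, we define the \emph{flux} of a vector field $b$ by
$$
\F_{n,\delta}:=\int_E\langle\nabla\psi,b\rangle\,d\alpha-\int_E\langle\nabla\phi,b\rangle\,d\sigma.
$$
Suppose that $b\in L^q(\g;\H)$, $q<\infty$, and that the densities of $\alpha,\sigma$ are in $L^{q'}(\g)$. For fixed $\delta$, replacing $b$ by $b^n$ changes the flux by $o(1)$ as $n\to\infty$. The flux of $b^n$ equals $\delta^{-1}\int\langle b^n(x)-b^n(y),h\rangle\,d\Gamma$. Hence
\begin{equation}\label{flux}
\F_{n,\delta}=\int_0^1\!\!\int\langle\Ee b^n(z_s)h,h\rangle\,d\Gamma\,ds+o(1)\qquad\text{as $n\to\infty$.}
\end{equation}

\section{A comparison principle for the continuity equation}\label{scomp}

In this section we compare the marginals of two plans. Assumption (iii) plays no role here.

\begin{theorem}[Comparison principle]\label{tcomp}
Let $b\in L^1\bigl((0,T);L^1(\g;\H)\bigr)$, let $\eta^1,\eta^2$ be $b$-plans and let $t\in[0,T]$.
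\begin{itemize}
\item[(a)] Assume {\rm(i)}, {\rm(ii)} and $\eta^1_s,\eta^2_s\le L\g$ for all $s$. Then, for all $\Lambda\ge2$,
$$
\|(\eta^1_t-\Lambda\eta^2_t)^+\|\le\|(\eta^1_0-\eta^2_0)^+\|+\frac{22L}{\sqrt{\log\Lambda}}\int_0^T\|\mu_s\|\,ds.
$$
\item[(b)] Assume {\rm(i$'$)}, $b\in L^1\bigl((0,T);L^q(\g;\H)\bigr)$, and that $\eta^1,\eta^2$ are $L^{q'}$-regular. Then
$$
\|(\eta^1_t-\eta^2_t)^+\|\le\|(\eta^1_0-\eta^2_0)^+\|.
$$
\end{itemize}
\end{theorem}

Part (a) rests on the following time-independent estimate, proved in Section~\ref{sfd}. What matters is that the coefficient of $\int_K\phi\,d\mu$ is $o(\Lambda)$.

\begin{proposition}[Flux estimate]\label{pflux}
Let $b\in L^1(\g;\H)$ with $\Ee b=P\mu$ and $\div_\g b\in L^1(\g)$. Let $\Lambda\ge2$, $\alpha\le\g$ and $\sigma\le\Lambda\g$, with $\sigma$ concentrated on a compact set $K\subset E$. Then, for any choice of potentials $(\psi_{n,\delta},\phi_{n,\delta})$,
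$$
\LS\Bigl(\F_{n,\delta}-\frac{11\Lambda}{\sqrt{\log\Lambda}}\int_K\phi_{n,\delta}\,d\mu\Bigr)\le0.
$$
\end{proposition}

\begin{lemma}[Derivative of the cost]\label{lder}
Let $\alpha_t,\sigma_t\ll\g$ and $\kappa_t$ be Borel families of finite positive measures such that $\int|b_t|\,d(\alpha_t+\sigma_t)+\|\kappa_t\|$ is integrable on $(0,T)$. Assume that, for every test function $\zeta$, the maps $t\mapsto\int\zeta\,d\alpha_t$ and $t\mapsto\int\zeta\,d\sigma_t$ are absolutely continuous on $[0,T]$, with
\begin{equation}\label{CE}
\frac d{dt}\int\zeta\,d\alpha_t=\int\langle\nabla\zeta,b_t\rangle\,d\alpha_t,\qquad
\frac d{dt}\int\zeta\,d\sigma_t=\int\langle\nabla\zeta,b_t\rangle\,d\sigma_t+\int\zeta\,d\kappa_t.
\end{equation}
Then $W_{n,\delta}(t):=W_{n,\delta}(\alpha_t,\sigma_t)$ is absolutely continuous. For a.e.\ $t$, any potentials $(\psi,\phi)$ at time $t$ satisfy
\begin{equation}\label{der}
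W_{n,\delta}'(t)\le\F_{n,\delta}(t)-\int\phi\,d\kappa_t.
\end{equation}
If moreover $\limsup_nW'_{n,\delta}$ is bounded above by an integrable function independent of $\delta$, then, with $\delta\downarrow0$ along a sequence,
\begin{equation}\label{fatou}
\|(\alpha_t-\sigma_t)^+\|\le\|(\alpha_0-\sigma_0)^+\|+\int_0^t\LS W'_{n,\delta}(s)\,ds.
\end{equation}
\end{lemma}

\begin{proof}
Since $\alpha_t,\sigma_t\ll\g$, the integrated form of \eqref{CE} extends by mollification to bounded Lipschitz functions on $\R^n$. So \eqref{dual} represents $W_{n,\delta}$ as a supremum of functions whose derivatives have a common integrable bound. This gives absolute continuity. For potentials at time $t$ we have
$$
W_{n,\delta}(t)-W_{n,\delta}(t-\tau)\le\int\psi\,d(\alpha_t-\alpha_{t-\tau})-\int\phi\,d(\sigma_t-\sigma_{t-\tau}).
$$
Almost every $t$ is a Lebesgue point of the $L^1(\g;\H)$-valued maps $b_t\,d\alpha_t/d\g$ and $b_t\,d\sigma_t/d\g$. Also $\tau^{-1}\int_{t-\tau}^t\kappa_s\,ds\to\kappa_t$ narrowly for a.e.\ $t$. Dividing by $\tau$ and letting $\tau\downarrow0$ gives \eqref{der}.

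In particular $W'_{n,\delta}\le\sqrt2\,\delta^{-1}\int|b_t|\,d(\alpha_t+\sigma_t)$. Now \eqref{fatou} follows from Lemma~\ref{llimit} and Fatou's lemma, applied first in $n$ and then in $\delta$.
\end{proof}

\begin{lemma}[Marked trajectories]\label{lmark}
Let $\eta$ and $\nu$ be finite positive measures on $\Omega$ and on $[0,T]\times E$, and let $\e>0$. Then there are a compact set $\Omega'\subset\Omega$ and a positive measure $\vartheta$ on $[0,T]\times\Omega'$, with second marginal at most $\eta$, such that
$$
\eta(\Omega\setminus\Omega')\le\|\nu\|+\e,\qquad\kappa\le\one_K\nu,\qquad\|\one_K\nu-\kappa\|\le\e.
$$
Here $K$ and $\kappa$ are the images of $[0,T]\times\Omega'$ and of $\vartheta$ under $(\tau,\omega)\mapsto(\tau,\omega(\tau))$.
\end{lemma}

\begin{proof}
Kellerer's theorem \cite{K} concerns two measures $\eta,\nu$ of equal mass on Polish spaces and a Borel subset $\mathcal R$ of the product. It states that the supremum of $\Sigma(\mathcal R)$ over couplings $\Sigma$ equals the infimum of $\eta(A)+\nu(B)$ over Borel sets with $\one_{\mathcal R}(\omega,z)\le\one_A(\omega)+\one_B(z)$.

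We apply it to the closed set $\mathcal R=\{(\omega,(\tau,x)):\omega(\tau)=x\}$, after equalizing the masses by means of an isolated point related to nothing. Restricting a nearly optimal coupling to $\mathcal R$, we get a measure $\tilde\vartheta$ on $[0,T]\times\Omega$ whose second marginal is at most $\eta$ and whose image is at most $\nu$. We also get admissible sets with $\eta(A)+\nu(B)\le\|\tilde\vartheta\|+\e/2$.

Choose a compact $\Omega'\subset\Omega\setminus A$ with $\eta(\Omega\setminus\Omega')\le\eta(A)+\e/2$. Then $K\subset B$, so
$$
\eta(\Omega\setminus\Omega')+\nu(K)\le\|\tilde\vartheta\|+\e\le\|\nu\|+\e.
$$
Let $\vartheta$ be the restriction of $\tilde\vartheta$ to $[0,T]\times\Omega'$. Then $\kappa\le\one_K\nu$ and $\|\kappa\|\ge\|\tilde\vartheta\|-\eta(\Omega\setminus\Omega')\ge\nu(K)-\e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tcomp}]
By the chain rule along trajectories, the marginals of the plans considered solve \eqref{CE} without source.

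(b) Take $\alpha_t=\eta^1_t$, $\sigma_t=\eta^2_t$ and $\kappa=0$, and let $L$ bound the $L^{q'}$ norms of the densities. By \eqref{flux}, \eqref{commute} and \eqref{mccann}, for every $M\ge0$,
$$
\limsup_n\F_{n,\delta}(t)\le M\limsup_n\int|h|^2\,d\Gamma+2L\|(g_t-M)^+\|_{L^q(\g)}.
$$
The choice $M=0$ gives the integrable bound required in Lemma~\ref{lder}. Letting $\delta\downarrow0$ and then $M\to\infty$, Lemma~\ref{llimit} gives $\LS\F_{n,\delta}(t)\le0$. We conclude by \eqref{fatou}.

(a) We may assume $L=1$. Set $\beta:=22/\sqrt{\log\Lambda}$, and apply Lemma~\ref{lmark} to $\eta^2$ and $\nu=\beta\mu_t\,dt$. The sections $K_t$ of $K$ are compact, and $\kappa=\kappa_t\,dt$ with $\kappa_t\le\beta\one_{K_t}\mu_t$. Let $\alpha_t:=\eta^1_t$, and define $\sigma_t$ by
$$
\int\zeta\,d\sigma_t:=\frac\Lambda2\int_{\Omega'}\zeta(\omega(t))\,d\eta^2(\omega)+\frac\Lambda2\int_{\{\tau\le t\}}\zeta(\omega(t))\,d\vartheta(\tau,\omega).
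$$
Then $\sigma_t\le\Lambda\eta^2_t\le\Lambda\g$, and $\sigma_t$ is concentrated on $K_t$. In the second integral, write
$$
\zeta(\omega(t))=\zeta(\omega(\tau))+\int_\tau^t\langle\nabla\zeta,b_s\rangle(\omega(s))\,ds.
$$
This shows that \eqref{CE} holds with source $\frac\Lambda2\kappa_t$.

By \eqref{flux}, \eqref{commute} and \eqref{mccann}, we have $\limsup_n\F_{n,\delta}(t)\le2\Lambda\|\mu_t\|$. So \eqref{fatou} applies. Since $0\le\phi\le1$, \eqref{der} gives
$$
W'_{n,\delta}(t)\le\Bigl(\F_{n,\delta}(t)-\frac{\beta\Lambda}2\int_{K_t}\phi\,d\mu_t\Bigr)+\frac\Lambda2\|\beta\one_{K_t}\mu_t-\kappa_t\|.
$$
By Proposition~\ref{pflux}, the upper limit of the bracket is nonpositive. Hence
$$
\|(\eta^1_t-\Lambda\eta^2_t)^+\|\le\|(\alpha_t-\sigma_t)^+\|\le\|(\alpha_0-\sigma_0)^+\|+\Lambda\e/2.
$$
As $\Lambda\ge2$, we have $\|(\alpha_0-\sigma_0)^+\|\le\|(\eta^1_0-\eta^2_0)^+\|+\eta^2(\Omega\setminus\Omega')$. The last term is at most $\beta\int_0^T\|\mu_s\|\,ds+\e$. It remains to let $\e\downarrow0$.
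\end{proof}

\section{The flow: uniqueness, existence and stability}\label{sflow}

\subsection{Trajectories do not branch}

\begin{proposition}\label{pgraph}
Under the assumptions of Theorem~\ref{main1}, every tame $b$-plan $\eta$ is \emph{deterministic}: its conditional laws $\eta^x$, given $\omega(0)=x$, are Dirac masses for $\eta_0$-a.e.\ $x$. Under those of Theorem~\ref{main2}, the same holds for the sum of a tame plan and an $L^{q'}$-regular one.
\end{proposition}

\begin{proof}
Let $r=\infty$ in the first case and $r=q'$ in the second. Suppose first that $\eta$ is $L^r$-regular and not deterministic. By separability there are a time $t$ and disjoint Borel sets $B_1,B_2\subset E$ such that the functions $w_i(x):=\eta^x(\{\omega(t)\in B_i\})$ satisfy $\int w_1w_2\,d\eta_0>0$. The plans
$$
\eta^1:=w_2(\omega(0))\one_{B_1}(\omega(t))\,\eta,\qquad\eta^2:=w_1(\omega(0))\one_{B_2}(\omega(t))\,\eta
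$$
are $L^r$-regular and have the same nonzero initial marginal. Their marginals at time $t$ are mutually singular. This contradicts Theorem~\ref{tcomp}, letting $\Lambda\to\infty$ in case (a).

In general, for each $\e>0$ there is an $L^r$-regular $\eta'\le\eta$ with $\|\eta-\eta'\|\le\e$. Since $\eta'$ is deterministic, $\int\bigl(1-\max_\omega\eta^x(\{\omega\})\bigr)\,d\eta_0(x)\le\e$. The claim follows.
\end{proof}

\subsection{Existence of a tame flow}

We use a quantitative form of tameness. We say that a plan $\eta$ is \emph{$C$-tame} if $\eta_0=\g$ and, for every integer $M\ge1$, there is $\eta^M\le\eta$ with
$$
\eta^M_t\le e^M\g\quad\forall t\in[0,T],\qquad\|\eta-\eta^M\|\le\frac C{\log(1+M)}.
$$

\begin{lemma}[Compactness]\label{lcpt}
Let $b_n\to b$ in $L^1\bigl((0,T);L^1(\g;\H)\bigr)$, and let $\eta^n$ be $C$-tame $b_n$-plans, with $C$ independent of $n$. Then $(\eta^n)$ is tight, and its limit points are $C$-tame $b$-plans.
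\end{lemma}

\begin{proof}
Fix $M$. Write a trajectory as the sum of $\omega(0)$ and of the primitives of $b_n\one_{\{|b_n|\le R\}}$ and $b_n\one_{\{|b_n|>R\}}$ along it. The law of $\omega(0)$ is tight. The first primitive lies in a fixed compact subset of $\Omega$, by Ascoli's theorem and the compactness of $\H\subset E$. The $\eta^{n,M}$-integral of the uniform norm of the second one is at most a constant times $e^M\iint_{\{|b_n|>R\}}|b_n|\,d\g\,dt$. This tends to $0$ as $R\to\infty$, uniformly in $n$. So for every $\e>0$ there is a compact set whose $\e$-neighbourhood carries all but $\e$ of each $\eta^{n,M}$. As $\Omega$ is complete, $(\eta^{n,M})_n$ is tight. Hence so is $(\eta^n)$.

Pass to a subsequence along which $\eta^n\to\eta$ and $\eta^{n,M}\to\eta^M$ for all $M$. The inequalities defining $C$-tameness are preserved. If $v:[0,T]\times E\to\H$ is bounded and continuous, then
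$$
\int1\wedge\Bigl\|\omega(t)-\omega(0)-\int_0^tv_s(\omega(s))\,ds\Bigr\|_E\,d\eta^M\le C'e^M\|b-v\|_{L^1},
$$
because this holds for $\eta^{n,M}$ and $b_n$, and the integrand is continuous. Let $v\to b$ in $L^1$. Since $\eta^M_s\le e^M\g$, we find that each $\eta^M$ is a $b$-plan. Therefore $\eta$ is one too.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main1} and~\ref{main2}]
{\bf Step 1.} (Smooth flows.) Let $b^n_t$ be the smoothing of $b_t$, and set $f_t:=[\div_\g b^n_t]^-$. By \eqref{commute} and Jensen's inequality, $\int e^{f_t/k(t)}\,d\g_n\le2$. Let $X^n(t,x)$ be the maximal solution of the ODE for $b^n$ in $\R^n$, defined for $t<\tau(x)\le T$. Set $A_t(x):=\int_0^tf_s(X^n(s,x))\,ds$. The Jacobian of the injective map $X^n(t,\cdot)$ with respect to $\g_n$ is $\exp\int_0^t\div_\g b^n_s(X^n(s,\cdot))\,ds\ge e^{-A_t}$. Therefore
\begin{equation}\label{jac}
\int_{\{\tau>t\}}e^{-A_t}F(X^n(t,\cdot))\,d\g_n\le\int F\,d\g_n\qquad\forall F\ge0.
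\end{equation}
From $f/k\le A+e^{f/k-A}$ we get
$$
\frac d{dt}\log(1+A_t)\le k(t)\bigl(1+e^{-A_t}e^{f_t(X^n(t,\cdot))/k(t)}\bigr).
$$
So \eqref{jac} gives $\int\log(1+A_\tau)\,d\g_n\le3\|k\|_{L^1}$. It also gives
$$
\int_{\{A_\tau\le M\}}\int_0^\tau|b^n_t(X^n(t,\cdot))|\,dt\,d\g_n\le e^M\|b\|_{L^1}.
$$
Hence almost every trajectory has finite length and is defined on $[0,T]$.

Extend $X^n$ to $E$ by leaving $x-\pi_nx$ fixed. Its law $\eta^n$ is $3\|k\|_{L^1}$-tame, with $\eta^{n,M}$ the image of $\one_{\{A_T\le M\}}\g$.

{\bf Step 2.} (The limit.) By Lemma~\ref{lcpt}, a subsequence of $(\eta^n)$ converges to a $3\|k\|_{L^1}$-tame $b$-plan $\eta$. By Proposition~\ref{pgraph}, $\eta$ is the law of a tame flow $X$. Let $\tilde\eta$ be any tame plan or, in Theorem~\ref{main2}, any $L^{q'}$-regular plan. Then $\eta+\tilde\eta$ is deterministic and $\tilde\eta_0\ll\g$. So $\tilde\eta$ is carried by $X$.

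{\bf Step 3.} (Density bounds.) We argue as in \cite{AF}. Let $J$ be the right hand side of \eqref{Ls}. Let $w_t\le e^M$ be the density of $\eta^{n,M}_t$, and set $N:=\sup_t\int w_t^r\,d\g<\infty$. The Jacobian bound and the inequalities of Jensen and H\"older give
$$
\int w_t^r\,d\g\le\int_{\{A_T\le M\}}e^{(r-1)A_T}\,d\g\le\frac1T\int_0^T\!\!\int e^{(r-1)Tf_s}w_s\,d\g\,ds\le J^{1-1/r}N^{1/r}.
$$
Thus $N\le J$, and \eqref{Ls} follows by letting $M\to\infty$ and then $n\to\infty$. Finally, $A_T\le\int_0^T\|[\div_\g b_t]^-\|_{L^\infty(\g)}\,dt$, which gives the last assertion of Theorem~\ref{main1}.
\end{proof}

\subsection{Stability, semigroup property and examples}

\begin{corollary}[Stability and semigroup property]
Let $b$ and $b_n$ satisfy the assumptions of Theorem~\ref{main1} or of Theorem~\ref{main2}, and let $X$, $X_n$ be their tame flows.
\begin{itemize}
\item[(a)] Assume that $b_n\to b$ in $L^1\bigl((0,T);L^1(\g;\H)\bigr)$, and that the functions $k_n$ in {\rm(iii)} are bounded in $L^1(0,T)$. Then $\sup_t\|X_n(t,\cdot)-X(t,\cdot)\|_E\to0$ in $\g$-probability. No uniform bound on $\Ee b_n$ is needed.
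\item[(b)] If $X^s$ is the tame flow starting at time $s$, then, for $\g$-a.e.\ $x$, we have $X(t,x)=X^s(t,X(s,x))$ for all $t\in[s,T]$.
\end{itemize}
\end{corollary}

\begin{proof}
(a) The law of $X_n$ is $3\|k_n\|_{L^1}$-tame by Step 2 above. By Lemma~\ref{lcpt} and uniqueness, these laws converge to that of $X$. Hence $(x,X_n(\cdot,x))\to(x,X(\cdot,x))$ in law, which is equivalent to convergence in probability (see \cite[\S4.3]{AF}).

(b) The law of the restriction of $X$ to $[s,T]$ is a tame plan on that interval. So it is carried by $X^s$.
\end{proof}

\begin{remark}[The uniqueness class]\label{rsharp}
The exponent $q'$ in Theorem~\ref{main2} cannot be lowered. Let $1\le r<q'$, and take $d$ so large that $\frac1q+\frac{d-1}{dr}>1$. Bru\`e, Colombo and Kumar \cite[Theorem~1.1]{BCK} construct a compactly supported divergence-free field in $C([0,1];W^{1,q}\cap L^{r'}(\R^d))$ with two distinct nonnegative solutions in $C([0,1];L^r)$ having the same initial datum. Map a large open cube onto $\R^d$, coordinate by coordinate, so that normalized Lebesgue measure becomes $\g_d$. The transformed field satisfies the assumptions of Theorem~\ref{main2}. The superposition principle \cite{AC} then gives two $L^r$-regular plans which cannot both be carried by $X$. The case $q=1$ shows that in Theorem~\ref{main1} tame plans cannot be replaced by $L^r$-regular ones for any $r<\infty$.
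\end{remark}

\begin{remark}[Examples]\label{rex}
A bounded divergence-free field in $L^1\bigl((0,T);BD(\R^d)\bigr)$ satisfies (i)--(iii) for $\g=\g_d$, since $\div_\g b=-\langle b,x\rangle$. Any generalized regular Lagrangian flow in the sense of \cite{ABRV} becomes a tame plan when weighted by the Gaussian density of the starting point. So it is induced by $X$.

For an infinite-dimensional example, fix $0\ne\xi\in C_c^\infty(1,2)$ and let $v_j(z):=2^{-j}\sin(2^j|z|)\xi(|z|)z^\perp$ act in the plane spanned by $e_{2j},e_{2j+1}$. The field $b=\one_{\{x_1>0\}}\sum_jv_j(x_{2j},x_{2j+1})$ has zero Gaussian divergence. It satisfies (i), because the blocks $\Ee v_j$ are uniformly bounded. It has a jump, and by the Borel--Cantelli lemma $\|\Ee b\|_{HS}=\infty$ a.e.\ on $\{x_1>0\}$.
\end{remark}

\section{Dimension-free estimates}\label{sfd}

This section proves Proposition~\ref{pflux}. By Lemma~\ref{lrank}, the singular part of $\Ee b$ splits into pieces close to $(a\odot c)\,m$, with $a,c$ constant and $m\ge0$. In $\R^d$, the identity $\div\div\Ee b=\Delta\div b$ shows that $\partial_a\partial_cm$ is then negligible at small scales; compare the rigidity results for constant polar in \cite{R}. Under an operator norm bound the absolutely continuous part contributes infinitely many terms to this identity, and we cannot control their sum. We therefore work in the plane spanned by $a$ and $c$, and use the sign of $m$ to dispose of the remaining directions.

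\subsection{A rigidity inequality}

\begin{lemma}\label{lrigid}
Let $\lambda$ be a measure on $\R^n$ with a smooth positive density, and let $\div_\lambda$ be the associated divergence. Let $\Pi$ be an orthogonal projection, $\delta>0$ and $C_0,M\ge1$. Let $V=\Pi V$ be a smooth vector field and $F$ a smooth function, with $V,F,\div_\lambda V\in L^1(\lambda)$. Then
$$
\int|V|\,d\lambda\le\frac1M\int F^+\,d\lambda+C\int\mathcal D\,d\lambda,
$$
where $C$ depends only on $C_0$ and $M$, and
$$
\mathcal D:=F^-+|V-\delta\Pi\nabla F|+\delta\|\Pi(\Ee V)\Pi\|_\op+(\delta\div_\lambda V-C_0F^+)^+.
$$
\end{lemma}

\begin{proof}
We may assume $\mathcal D\in L^1(\lambda)$. Take a continuous $\beta$ with $\one_{[-1,M]}\le\beta\le\one_{[-2,M+1]}$, and set
$$
\ell(s):=-e^{-C_0(s^+)^2/2}\int_s^\infty e^{C_0(t^+)^2/2}\beta(t)\,dt.
$$
Then $\ell\le0$ is bounded, and $\ell'=C_0s^+|\ell|+\beta$ is continuous with compact support. For $\iota>0$ let $R:=\sqrt{|V|^2+\iota^2}$ and $s:=F/R$. We have
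$$
\delta\div_\lambda(\ell(s)V)=\ell(s)\,\delta\div_\lambda V+\ell'(s)\frac{\langle V,\delta\Pi\nabla F\rangle}R-s\ell'(s)\frac{\delta\langle(\Ee V)V,V\rangle}{R^2}.
$$
The field $\ell(s)V$ and all these terms are integrable, so the left hand side has zero integral. Moreover $\div_\lambda V=0$ a.e.\ outside $U:=\{V\ne0\}$. Therefore
$$
\int_U\ell'(s)\frac{|V|^2}R\,d\lambda\le C_0\int_U|\ell(s)|F^+\,d\lambda+C\int\mathcal D\,d\lambda.
$$
Let $\iota\downarrow0$, so that $s=F/|V|$ on $U$. The equation for $\ell'$ gives $\int_U\beta(s)|V|\,d\lambda\le C\int\mathcal D\,d\lambda$. Finally, $|V|\le F^-$ where $s<-1$, and $|V|\le F^+/M$ where $s>M$.
\end{proof}

\subsection{Mixed differences of the deformation measure}

In this subsection $b\in L^1(\g;\H)$, $\Ee b=P\mu$ and $\div_\g b\in L^1(\g)$. Let $a,c\in\H_\infty$ be unit vectors. We call a finite positive measure $m=w\mu$ an \emph{$\e$-piece with directions $a,c$} if, for some Borel set $A$,
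$$
\int_E\|\one_AP-w\,a\odot c\|_\op\,d\mu\le\e\|m\|.
$$

\begin{proposition}\label{pmixed}
For every $\tau>0$ there is $\e>0$, depending only on $\tau$, such that every $\e$-piece $m$ with directions $a,c$ satisfies
$$
\limsup_{\delta\downarrow0}\sup_{\zeta\in\B_\delta}\Bigl|\int D_{\delta a}D_{\delta c}\zeta\,dm\Bigr|\le\tau\|m\|.
$$
\end{proposition}

\begin{proof}
Assume $\|m\|=1$ and $\e\le1$. In this proof $C$ and $C_0$ are absolute constants.

{\bf Step 1.} (Localization.) Choose $N\ge2$ and $\chi\in C_c^\infty(\R^N)$ such that $a,c\in\H_N$ and $\int|\chi-\one_A|\,d\mu\le\e$. Let $S\subset\H_N$ be a plane containing $a$ and $c$, with orthonormal basis $f_1,f_2$, and let $\Pi$ be the projection on $S^\perp$. We write $\partial_i=\partial_{f_i}$, and $\Delta_S$, $\tr_S$ for the Laplacian and the trace in $S$.

Let $G$ be the density of $\g_N$. The $\sigma$-finite measure $\lambda:=G^{-1}\g$ is invariant under translations along $S$. We use the same letter for its image on $\R^n$, $n\ge N$. On $\R^n$ set
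$$
v:=\chi Gb^n,\qquad\hat m:=GR_nm,\qquad B:=b^n\odot\nabla(\chi G),
$$
so that $\int\hat m\,d\lambda=1$. Then
\begin{equation}\label{Ev}
\Ee v=(a\odot c)\hat m+B+B',\qquad\limsup_n\int\|B'\|_\op\,d\lambda\le2\e.
\end{equation}
Indeed, by \eqref{commute} the last integral is at most
$$
\iint\|e^{-2\e_n}\chi(z)P(x)-w(x)\,a\odot c\|_\op\,p_n(x,dz)\,d\mu(x),
$$
which tends to $\int\|\chi P-w\,a\odot c\|_\op\,d\mu$.

As $n\to\infty$, the matrix field $B$ converges in $L^1(\lambda)$ for the Hilbert--Schmidt norm. The function $\div_\lambda v=G(\chi\div_\g b^n+\langle\nabla\chi,b^n\rangle)$ also converges in $L^1(\lambda)$. Fix a test function $F_0$, vanishing for large $|\pi_Nx|$, at distance at most $\e$ in $L^1(\lambda)$ from $\lim_n\tr_SB$.

{\bf Step 2.} (Convolution along $S$.) Let $\rho$ be the probability density on $S$ proportional to $\exp(-\sqrt{1+|y|^2})$. Its first and second derivatives and its Laplacian are bounded in modulus by $C_0\rho$. For a kernel $\varrho$ on $S$ write
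$$
[\varrho]f(x)=[\varrho]_\delta f(x):=\int_Sf(x-\delta y)\varrho(y)\,dy,\qquad\text{so that}\quad\delta\partial_i[\varrho]f=[\partial_i\varrho]f.
$$
We write $Y\approx Y'$ if $\LS\int|Y-Y'|\,d\lambda\le C\e$, using the operator norm for matrices. Translations along $S$ are continuous in $L^1(\lambda)$, also for Hilbert-valued maps. So Step 1 gives $[\rho]\tr_SB\approx F_0$. It also gives $[\varrho]B\approx0$ and $[\varrho]\div_\lambda v\approx0$ whenever $\varrho$ is a first or second derivative of $\rho$, since these kernels have zero mean.

We use the compatibility identities
$$
\Delta_S\Pi v=2\sum_{i=1}^2\partial_i\bigl(\Pi(\Ee v)f_i\bigr)-\Pi\nabla\tr_S\Ee v,\qquad
\sum_{i,j=1}^2\partial_i\partial_j\langle(\Ee v)f_i,f_j\rangle=\Delta_S\tr_S\Ee v,
$$
together with $\div_\lambda v=\tr_S\Ee v+\div_\lambda\Pi v$. Set
$$
V:=-\delta\Delta_S[\rho]\Pi v,\qquad F:=[\rho]\tr_S\Ee v-F_0,\qquad\theta:=\langle a,c\rangle.
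$$
Since $\Pi(a\odot c)=0$ and $\tr_S(a\odot c)=\theta$, these identities and \eqref{Ev} give
\begin{align*}
F&\approx\theta[\rho]\hat m,\\
V-\delta\Pi\nabla F&=-2\sum_i[\partial_i\rho]\Pi(\Ee v)f_i+\delta\Pi\nabla F_0\approx0,\\
\delta\Pi(\Ee V)\Pi&=-[\Delta_S\rho]\Pi(\Ee v)\Pi\approx0,\\
\delta\div_\lambda V&=[\Delta_S\rho](\tr_S\Ee v-\div_\lambda v)\approx\theta[\Delta_S\rho]\hat m.
\end{align*}
The second compatibility identity also gives
\begin{equation}\label{divdiv}
[\partial_a\partial_c\rho]\hat m\approx[\Delta_S\rho]\tr_S\Ee v\approx\delta\div_\lambda V.
\end{equation}

{\bf Step 3.} (Rigidity.) Apply Lemma~\ref{lrigid} to $(V,F)$ if $\theta\ge0$, and to $(-V,-F)$ otherwise. Since $\hat m\ge0$ and $|\Delta_S\rho|\le C_0\rho$, the four relations above show that $\mathcal D\approx0$. Hence $\LS\int|V|\,d\lambda\le C/M+C_M\e$ for every $M\ge1$, with $C_M$ depending only on $M$.

Multiply \eqref{divdiv} by $\zeta\in\B_\delta$ and integrate. For large $n$ we have $|\int\zeta\,\delta\div_\lambda V\,d\lambda|\le\int|V|\,d\lambda$. The kernel $\partial_a\partial_c\rho$ is even, so $\int\zeta\,[\partial_a\partial_c\rho]\hat m\,d\lambda\to\int[\partial_a\partial_c\rho]\zeta\,dm$ by \eqref{Rn}. Therefore
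\begin{equation}\label{smoothmixed}
\limsup_{\delta\downarrow0}\sup_{\zeta\in\B_\delta}\Bigl|\int\delta^2\partial_a\partial_c[\rho]_\delta\zeta\,dm\Bigr|\le\frac CM+C_M\e.
\end{equation}

{\bf Step 4.} (Finite differences.) Let $\iota\in(0,1)$ and $\zeta\in\B_\delta\subset\B_{\iota\delta}$. Then $|\zeta-[\rho]_{\iota\delta}\zeta|\le C\iota$. Also $D_{\delta a}D_{\delta c}[\rho]_{\iota\delta}\zeta$ is an average of translates of $\delta^2\partial_a\partial_c[\rho]_{\iota\delta}\zeta$. By \eqref{smoothmixed} at scale $\iota\delta$, the upper limit in the statement is at most $C\iota+\iota^{-2}(C/M+C_M\e)$. We choose $\iota$, then $M$, then $\e$.
\end{proof}

A nonnegative function in the plane with $\partial_1\partial_2m=0$ is the sum of two nonnegative functions, each constant along one coordinate direction. The next statement is a dual and stable form of this fact.

\begin{corollary}\label{cmin}
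For every $\tau>0$ there is $\e>0$, depending only on $\tau$, such that every $\e$-piece $m$ with directions $a,c$ satisfies
$$
\limsup_{\delta\downarrow0}\sup_{\zeta_1,\zeta_2\in\B_\delta}\int\min\{D_{\delta a}\zeta_1,D_{\delta c}\zeta_2\}\,dm\le\tau\|m\|.
$$
\end{corollary}

\begin{proof}
Fix an integer $L\ge4/\tau$. Let $\Psi:=\min\{D_{\delta a}\zeta_1,D_{\delta c}\zeta_2\}-2/L$, and let $\Psi_{ij}(x):=\Psi(x+i\delta a+j\delta c)$ for $0\le i,j<L$. The differences telescope, so
$$
r_i:=-\sum_j\Psi_{ij}\ge0,\qquad r'_j:=-\sum_i\Psi_{ij}\ge0.
$$
Let $r:=\sum_ir_i=\sum_jr'_j$ and $Y_{ij}:=\Psi_{ij}+r_ir'_j/r$, with $0/0=0$. Then $Y_{ij}\ge\Psi_{ij}$, and the matrix $(Y_{ij})$ has zero row and column sums at every point. Since $r_i,r'_j\le r$, we have $Y_{ij}\in C_L\B_\delta$, with $C_L$ depending only on $L$. Consequently
$$
L^2\Psi(x)\le\sum_{i,j}Y_{ij}(x-i\delta a-j\delta c)=\sum_{i,j}D_{-i\delta a}D_{-j\delta c}Y_{ij}(x).
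$$
Each term on the right is a sum of $ij$ translates of $D_{\delta a}D_{\delta c}Y_{ij}$. For $\e$ small, Proposition~\ref{pmixed} therefore bounds the upper limit of $\sup\int\Psi\,dm$ by $\tau\|m\|/2$. As $2/L\le\tau/2$, we are done.
\end{proof}

\subsection{Proof of the flux estimate}

We use the notation of Proposition~\ref{pflux}, dropping the indices of the potentials and of the optimal plan $\Gamma$. By \eqref{mccann},
\begin{equation}\label{dens}
(z_s)_\#\Gamma\le\Lambda^{1-s}\g_n\qquad\forall s\in[0,1].
\end{equation}
Fix $\tau\in(0,1/6)$, and let $\e\le\tau$ be given by Corollary~\ref{cmin} with $\tau^3$ in place of $\tau$.

\smallskip
{\bf Step 1.} (Decomposition.) Write $\mu=g\g+\one_Z\mu$ with $\g(Z)=0$, and let $w$ be as in Lemma~\ref{lrank}. The operators $a\odot c$ with $|a|=|c|=1$ form a separable set, in which those with $a,c\in\H_\infty$ are dense. So we can find finitely many disjoint Borel sets $A_j\subset Z\cap K$, covering $Z\cap K$ up to $\mu$-measure $\tau$, and unit vectors $a_j,c_j\in\H_\infty$, such that $\|P-w\,a_j\odot c_j\|_\op\le\e w$ on $A_j$. The measures $m_j:=\one_{A_j}w\mu$ are $\e$-pieces, and $\sum_jm_j\le2\cdot\one_K\mu$. As quadratic forms,
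$$
P\mu\le(g\g+\one_{E\setminus K}\mu+\nu)I+\sum_j(a_j\odot c_j)m_j,
$$
where $\nu\ge0$ and $\|\nu\|\le\tau(1+2\|\mu\|)$. By \eqref{commute}, for large $n$,
\begin{equation}\label{split}
\langle\Ee b^n\,h,h\rangle\le|h|^2R_n(g\g+\one_{E\setminus K}\mu+\nu)+\sum_j|\langle h,a_j\rangle\langle h,c_j\rangle|\,R_nm_j.
\end{equation}
We insert this bound into \eqref{flux}.

The term with $\nu$ contributes at most $2\Lambda\|\nu\|$. The term with $g$ contributes at most $M\int|h|^2\,d\Gamma+2\Lambda\int(g-M)^+\,d\g$ for every $M$. Its upper limit is thus zero by Lemma~\ref{llimit}.

For the term with $\one_{E\setminus K}\mu$, note that $z_s$ lies within distance $\sqrt2\,\delta$ of $\pi_nK$. So the function $\chi_{n,\delta}:=1\wedge(3-\dist(\cdot,\pi_nK)/\delta)^+$, which belongs to $\B_\delta$, equals $1$ at $z_s$. By \eqref{Rn}, this term contributes at most $2\Lambda\int_{E\setminus K}\chi_{n,\delta}\,d\mu+o(1)$. For $x\notin K$, the distance $\dist(\pi_nx,\pi_nK)$ is nondecreasing in $n$. It is eventually positive, because $K$ is compact and the $e_i^*$ separate points. Hence the upper limit of this term is zero too.

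\smallskip
{\bf Step 2.} (Pointwise bounds along segments.) For $s\in(0,1)$ define
$$
u_s(z):=\sup_{x'\in\R^n}\Bigl\{\psi(x')-\frac{|x'-z|^2}{2(1-s)\delta^2}\Bigr\}.
$$
This function is $\sqrt2/\delta$-Lipschitz, and $0\le u_s\le\phi\le1$. For $\Gamma$-a.e.\ $(x,y)$ and all $x'$,
$$
\psi(x')\le\phi(y)+\frac{|x'-y|^2}{2\delta^2}\le\phi(y)+\frac{|z_s-y|^2}{2s\delta^2}+\frac{|x'-z_s|^2}{2(1-s)\delta^2},
$$
with equality throughout for $x'=x$. So the supremum defining $u_s(z_s)$ is attained at $x$, and it equals $\phi(y)+s|h|^2/2$. In particular
\begin{equation}\label{price}
s|h|^2\le2\phi(z_s).
\end{equation}

Now let $s\le1/2$ and let $e\in\R^n$ be a unit vector. Set $d_\pm:=D_{\pm\tau\delta e}u_s$ and
$$
\Psi^e_s:=\frac{u_s^2(\cdot+\tau\delta e)+u_s^2(\cdot-\tau\delta e)-2u_s^2}{\tau^2}=\frac{2u_s(d_++d_-)+d_+^2+d_-^2}{\tau^2}.
$$
The function $u_s+|\cdot|^2/\delta^2$ is convex, so $d_++d_-\ge-2\tau^2$. Hence
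\begin{equation}\label{positive}
\Psi^e_s+4\phi\ge\tau^{-2}(d_+^2+d_-^2)\ge0\qquad\text{everywhere.}
\end{equation}
Using $x$ as a competitor for $u_s(z_s\pm\tau\delta e)$, we get $d_\pm(z_s)\ge\pm\tau\langle h,e\rangle-\tau^2$. Since $|h|\le\sqrt2$, it follows that
\begin{equation}\label{he}
\langle h,e\rangle^2\le(\Psi^e_s+4\phi)(z_s)+3\tau.
\end{equation}

For unit vectors $a,c$, the inequality between arithmetic and geometric means gives
$$
|\langle h,a\rangle\langle h,c\rangle|\le\frac{\min\{\langle h,a\rangle^2,\langle h,c\rangle^2\}+s|h|^2}{2\sqrt s}.
$$
Combining this with \eqref{price} and \eqref{he}, we obtain, for $\Gamma$-a.e.\ $(x,y)$,
\begin{equation}\label{major}
|\langle h,a\rangle\langle h,c\rangle|\le\Theta_s(z_s),\qquad
\Theta_s:=\frac{3\phi}{\sqrt s}+\one_{\{s\le1/2\}}\frac{\min\{\Psi^a_s,\Psi^c_s\}+3\tau}{2\sqrt s}.
\end{equation}
For $s>1/2$ this follows from \eqref{price} alone, because $2/s\le3/\sqrt s$. By \eqref{positive}, $\Theta_s\ge0$ on the whole of $\R^n$.

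\smallskip
{\bf Step 3.} (Conclusion.) Fix $j$ and take $a=a_j$, $c=c_j$. We have $\tau^2\Psi^e_s=D_{\tau\delta e}\zeta_e$, where $\zeta_e:=u_s^2-u_s^2(\cdot-\tau\delta e)$. The function $\zeta_e$ is bounded by $1$ and is $4\sqrt2/\delta$-Lipschitz, so it belongs to $\B_{\tau\delta}$. Corollary~\ref{cmin}, at scale $\tau\delta$, gives
$$
\limsup_{\delta\downarrow0}\ \sup_{n,\ s\le1/2}\int\min\{\Psi^a_s,\Psi^c_s\}\,dm_j\le\tau\|m_j\|,
$$
where $n$ ranges over the integers with $a,c\in\H_n$.

Since $\Theta_s\ge0$, \eqref{major} and \eqref{dens} bound the contribution of the $j$-th term of \eqref{split} by
$$
\int_0^1\Lambda^{1-s}\int\Theta_s\,R_nm_j\,d\g_n\,ds=\int_0^1\Lambda^{1-s}\int\Theta_s\,dm_j\,ds+o(1)\qquad\text{as $n\to\infty$.}
$$
Here we used \eqref{Rn}: for fixed $\delta$ and $\tau$, the functions $\sqrt s\,\Theta_s$ are uniformly bounded and uniformly Lipschitz. Finally,
$$
\int_0^1\frac{\Lambda^{1-s}}{\sqrt s}\,ds\le\Lambda\sqrt{\frac\pi{\log\Lambda}},\qquad\int_0^{1/2}\frac{ds}{2\sqrt s}\le1.
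$$
We sum over $j$, recall that $\sum_jm_j\le2\cdot\one_K\mu$, and add the terms of Step 1. This gives
$$
\LS\Bigl(\F_{n,\delta}-\frac{6\sqrt\pi\,\Lambda}{\sqrt{\log\Lambda}}\int_K\phi\,d\mu\Bigr)\le8\Lambda\tau\|\mu\|+2\Lambda\tau(1+2\|\mu\|).
$$
The left hand side does not depend on $\tau$, and $6\sqrt\pi<11$. Letting $\tau\downarrow0$ proves Proposition~\ref{pflux}.\qed

\end{document}
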